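\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Fi}{\mathbf{1}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vep}{\varepsilon}
\newcommand{\fin}{f_{\rm in}}

\begin{document}

\title[Darcy's law for a rarefied gas]{Darcy's law and thermal transpiration of a rarefied gas in a long periodic channel}
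\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady nonlinear Boltzmann equation in a pipe or a periodic porous plug which is $N$ cells long, has diffusely reflecting walls, and joins two reservoirs. The two pressures, the variation of the wall temperature along the channel, and the Knudsen number of the pores are all arbitrary. For hard and soft cutoff potentials and large $N$, we construct a nonnegative, locally unique solution. We prove that it obeys the kinetic Darcy law with thermal transpiration, with the optimal error $O(1/N)$ in a weighted $L^\infty$ norm. To our knowledge this law had been obtained from the nonlinear equation only by formal expansions. The Reynolds--Knudsen law for the thermomolecular pressure ratio follows. The estimates rest on the speeded backward bi-characteristic of Duan, Huang, Wang and Zhang, which gives bounds independent of the length of the channel.
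\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Boltzmann equation}
The distribution function $F=F(x,v)$ of a rarefied gas in steady motion satisfies
\begin{equation}\label{BE}
v\cdot\na_xF=Q(F,F),\qquad Q(F,G)=Q^+(F,G)-\nu[F]\,G,
\end{equation}
where $v\in\R^3$ and
\[
Q^+(F,G)(v)=\int_{\R^3}\!\int_{\Sp}B\,F(u')G(v')\dd\omega\dd u,\qquad
\nu[F](v)=\int_{\R^3}\!\int_{\Sp}B\,F(u)\dd\omega\dd u .
\]
Here $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+[(v-u)\cdot\omega]\omega$. With $\vartheta$ the angle between $\omega$ and $v-u$, we assume
\begin{equation}\label{kernel}
B=|v-u|^\kappa b(\vartheta),\qquad -3<\kappa\le1,\qquad 0<b(\vartheta)\le C|\cos\vartheta|\ \text{ a.e.}
\end{equation}
This covers hard spheres and all hard and soft potentials with angular cutoff. For $\theta>0$ we set
\[
M_\theta=\frac{e^{-|v|^2/2\theta}}{(2\pi\theta)^{3/2}},\qquad
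\mu_\theta=\frac{e^{-|v|^2/2\theta}}{2\pi\theta^2},\qquad
L_\theta f=-Q(M_\theta,f)-Q(f,M_\theta).
\]

\subsection{The channel and the boundary conditions}
Let $\T^2$ be a flat torus. The \emph{medium} is a connected open set $\CP\subset\R\times\T^2$ with $\CP+e_1=\CP$. Its wall $\Gamma=\pa\CP$ is nonempty, of class $C^2$, and transversal to $\{x_1=0\}$, and $\CP$ lies locally on one side of it. The cell is $Y=\CP/\Z e_1$. We call $\CP$ a \emph{pipe} if it lies in the product of $\R$ with a closed disc embedded in $\T^2$. Straight and corrugated tubes are pipes. Plane channels and periodic packings of solid grains are also admissible media.

The gas occupies
\[
\Omega_N=\CP\cap\{0<x_1<N\},\qquad N\in\mathbb N,\qquad \vep=1/N .
\]
Let $n$ be the normal on $\Gamma$ pointing out of $\CP$, and $\gamma_\pm=\{(x,v)\in\Gamma\times\R^3:\pm v\cdot n>0\}$. The wall temperature is $\theta(x_1)=\Theta(\vep x_1)$, where $\Theta\in C^2([0,1])$ is any positive function. The wall reflects diffusely:
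\begin{equation}\label{wall}
F|_{\gamma_-}=\mu_{\theta}\,\CJ F,\qquad \CJ F(x):=\int_{v\cdot n>0}F(x,v)\,v\cdot n\dd v .
\end{equation}
At the two ends, gas enters from reservoirs with pressures $p_0,p_1>0$:
\begin{equation}\label{ends}
F|_{x_1=0,\,v_1>0}=\frac{p_0}{\Theta(0)}M_{\Theta(0)},\qquad
F|_{x_1=N,\,v_1<0}=\frac{p_1}{\Theta(1)}M_{\Theta(1)} .
\end{equation}
We denote the integral over a cross-section by
\[
\{f\}_z:=\int_{\CP\cap\{x_1=z\}}\int_{\R^3}f\dd v\dd x_2\dd x_3 .
\]
The mass flux $j_N=\{v_1F\}_z$ of a solution does not depend on $z$.

\subsection{Main results}
For $\delta>0$ consider the cell problem
\begin{equation}\label{cell1}
v\cdot\na_x\chi+\delta L_1\chi=-v_1M_1\ \text{ in }Y\times\R^3,\qquad
\chi|_{\gamma_-}=\mu_1\CJ\chi,\qquad \int_Y\!\int\chi\dd v\dd x=0 .
\end{equation}
The parameter $\delta$ is the inverse Knudsen number of the pores. Define
\begin{equation}\label{coef}
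a(\delta)=-\int_Y\!\int v_1\chi\dd v\dd x,\qquad
\beta(\delta)=\frac1{2a(\delta)}\int_Y\!\int v_1(|v|^2-5)\chi\dd v\dd x .
\end{equation}
The \emph{kinetic Darcy law} is the following problem for a pressure $p(y)>0$, $0\le y\le1$, and a constant $J$:
\begin{equation}\label{darcy}
\left\{\begin{aligned}
&J=-\frac{a(\delta)}{\sqrt\Theta}\Big(p'-\beta(\delta)\,\frac p\Theta\,\Theta'\Big),\qquad \delta=p\,\Theta^{\frac{\kappa-3}2},\\
&p(0)=p_0,\qquad p(1)=p_1 .
\end{aligned}\right.
\end{equation}
The dependence of $a$ on the pressure is the Klinkenberg effect. The term containing $\beta$ is thermal transpiration. The first result says that this problem is always well posed.

\begin{theorem}\label{thm1}
For each $\delta>0$, problem \eqref{cell1} has a unique solution which is $O(e^{-\varpi|v|^2})$ for every $\varpi<\frac12$. The functions $a$ and $\beta$ are smooth, and
\begin{equation}\label{bounds}
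a(\delta)\ge c\,(1+\delta),\qquad |\beta(\delta)|\le\frac C{1+\delta}.
\end{equation}
If $\CP$ is a pipe, then $\beta(\delta)\to\frac12$ as $\delta\to0$. For all $p_0,p_1>0$ and all positive $\Theta\in C^2([0,1])$, problem \eqref{darcy} has a unique solution $(p,J)$.
\end{theorem}

The second result derives \eqref{darcy} from the Boltzmann equation. Fix $0<\varpi<1/(2\max\Theta)$ and put
\begin{equation}\label{weight}
m(v)=(1+|v|^2)^{-\frac12}e^{-\varpi|v|^2},\qquad \|f\|=\operatorname*{ess\,sup}|f|/m .
\end{equation}

\begin{theorem}\label{thm2}
Assume \eqref{kernel}. Let $p_0,p_1>0$ and a positive $\Theta\in C^2([0,1])$ be arbitrary. Let $(p,J)$ solve \eqref{darcy}, and set
\[
\varrho=p/\Theta,\qquad \mathcal M_N(x,v)=\varrho(\vep x_1)M_{\Theta(\vep x_1)}(v).
\]
There are $r_0,C_0,N_0>0$ such that for every $N\ge N_0$ the problem \eqref{BE}, \eqref{wall}, \eqref{ends} in $\Omega_N$ has exactly one solution with $\|F-\mathcal M_N\|\le r_0$. This solution is nonnegative, and
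\begin{equation}\label{main}
\|F-\mathcal M_N\|\le\frac{C_0}N,\qquad \Big|j_N-\frac JN\Big|\le\frac{C_0}{N^2}.
\end{equation}
The constants are uniform for $(p_0,p_1)$ in compact subsets of $(0,\infty)^2$.
\end{theorem}

As a consequence we find the pressure difference that a temperature difference maintains when no gas flows.

\begin{corollary}\label{cor}
Given $p_0$ and $\Theta$, let $p_*=p(1)$, where $p$ solves the differential equation in \eqref{darcy} with $J=0$ and $p(0)=p_0$. For large $N$ there is $p_1=p_*+O(1/N)$ for which the solution of Theorem \ref{thm2} has $j_N=0$. Moreover $p_*/p_0\to1$ as $p_0\to\infty$. If $\CP$ is a pipe, then
\[
p_*/p_0\to\sqrt{\Theta(1)/\Theta(0)}\qquad\text{as }p_0\to0 .
\]
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(a)] The solution need not be close to any global Maxwellian. The ratios $p_1/p_0$ and $\max\Theta/\min\Theta$ may be arbitrarily large. No convexity or finite horizon is assumed.
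\item[(b)] A Maxwellian at rest carries no mass flux. Hence the first rate in \eqref{main} is optimal whenever $J\neq0$.
\item[(c)] The macroscopic variable is one-dimensional, and each reservoir has the temperature of the adjacent wall. The threshold $N_0$ depends on the data. We do not treat dynamical stability, or uniqueness far from $\mathcal M_N$.
\end{itemize}
\end{remark}

\subsection{Comments and literature}

\noindent(a) \emph{Flow through capillaries and porous media.}
Laws of the form \eqref{darcy} go back to the experiments of Reynolds \cite{Re}, Knudsen \cite{Kn} and Klinkenberg \cite{Kl}. They are the standard tool for computing rarefied flows in long ducts \cite{SS}. They have been derived from kinetic equations by formal expansions for lubrication films \cite{FK}, for pipes and Knudsen pumps \cite{ADTY,So}, and for porous media \cite{CD}.

The rigorous results known to us concern other models or small data. For a gas without collisions, diffusion limits were obtained in thin tubes, in plane channels and among periodic scatterers \cite{Ba,BGT,BDG}. The linearized problem of thermal transpiration was analysed in \cite{CCLS}. Darcy's law was derived from the compressible Navier--Stokes system in \cite{Ma}, a regime in which the pores are much wider than the mean free path. For the nonlinear Boltzmann equation, Chen, Duan and Zhang \cite{CDZ} treated small perturbations of a global Maxwellian in an infinite isothermal layer, and found the decay rate of the heat equation. We know of no earlier proof of \eqref{darcy} from \eqref{BE}, even for a straight isothermal pipe.

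\medskip
\noindent(b) \emph{Steady solutions with non-isothermal walls.}
Bounded solutions in a fixed domain were constructed by Esposito, Guo, Kim and Marra \cite{EGKM} for hard potentials, and by Duan, Huang, Wang and Zhang \cite{DHWZ} for soft potentials. Recent extensions include Maxwell walls \cite{Me} and non-isothermal Couette flow \cite{CZ}. These works require a small temperature variation, with a threshold that depends on the domain. For large data, Arkeryd and Nouri \cite{AN} obtained $L^1$ solutions in three dimensions with a kernel truncated at small velocities. None of these results describes the limit $N\to\infty$.

\subsection{Strategy of the proof}
Free flights in $\CP$ can be arbitrarily long, and for $\kappa<0$ the collision frequency vanishes at large velocities. So neither the walls nor the collisions damp all particles at a uniform rate. The key idea of \cite{DHWZ} is to follow the steady equation along the \emph{speeded} velocity $\hat v=(1+|v|^2)^{-\kappa/2}v$, along which the damping rate is bounded below. It was observed there that this also works in unbounded domains, and it was used for weak shocks in \cite{DLZ}. We apply it to finite, half-infinite and infinite channels at once.

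\medskip
\noindent\emph{Step 1.} The speeded characteristic gives an $L^2$--$L^\infty$ type estimate, in the spirit of \cite{Gu10,DHWZ}, whose constant is independent of the length. As in \cite{DHWZ}, solvability follows by deforming $\nu-\lambda K$ from $\lambda=0$ to $\lambda=1$. The wall is handled by a strict contraction for the flux. Such a property was proved for bounded domains in \cite{CZ}.

\medskip
\noindent\emph{Step 2.} Testing the equation with the time-reversed solution of the cell problem gives an exact differential identity in $x_1$. This is a kinetic form of Tartar's oscillating test functions. The identity implies a Liouville theorem for solutions with zero flux.

\medskip
\noindent\emph{Step 3.} A blow-up argument, modelled on the compactness method of Avellaneda and Lin \cite{AL}, shows that the mass flux controls the distance to local equilibrium. Only the limiting problem, which has constant temperature, is studied in $L^2$. There the velocity decay improves by a splitting in the manner of Caflisch \cite{Ca}. This is why the temperature ratio is unrestricted.

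\medskip
\noindent\emph{Step 4.} The identity of Step 2 then becomes a first order ordinary differential equation with one unknown constant and two boundary conditions. Such a problem is nondegenerate whatever its coefficients are. We can therefore continue the solution from a global Maxwellian to the given data, without constructing boundary layers.

\subsection{Plan of the paper}
Section 2 collects estimates on the collision operator. Section 3 develops the linear theory. Section 4 treats the cell problem and proves Theorem \ref{thm1}. Section 5 proves Theorem \ref{thm2} and Corollary \ref{cor}. The Appendix contains two elementary lemmas.

\subsection{Notations}
The constants $C,c>0$ never depend on $N$. We write $\langle v\rangle=(1+|v|^2)^{1/2}$, $\nu_0=\langle v\rangle^\kappa$ and $\|s\|_*=\|s/\nu_0\|$. The space of functions with $\|f\|<\infty$ is $X$, or $X_\varpi$ when the weight matters. We set $Y_k=\CP\cap\{k<x_1<k+1\}$ and
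\[
[f]=\sup_{k\in\Z}\int_{Y_k}\!\int|f|\dd v\dd x,
\]
functions being extended by zero. Equations hold in the sense of distributions. If $\|f\|+\|v\cdot\na_xf\|_*<\infty$, then $f$ has traces bounded by $\|f\|m$, and both Green's formula and the formula along characteristics hold; see \cite{CIP}. Boundary conditions refer to these traces.

\section{Preliminaries}

\subsection{Basic properties of $L$}
We have $L_\theta=\nu_\theta-K_\theta$, where
\[
\nu_\theta=\nu[M_\theta]\sim\nu_0,\qquad K_\theta f=Q^+(M_\theta,f)+Q^+(f,M_\theta)-M_\theta\,\nu[f].
\]
The operator $L_\theta$ conserves mass, momentum and energy, and commutes with $v\mapsto-v$. It is symmetric in $L^2(M_\theta^{-1}\dd v)$, with kernel $\operatorname{span}\{1,v,|v|^2\}M_\theta$. Let $f^\perp$ be the component of $f$ orthogonal to this kernel, and put
\[
\CD(f)=\int\frac{f\,L_\theta f}{M_\theta}\dd v,\qquad |f|_\nu^2=\int\frac{\nu_0f^2}{M_\theta}\dd v .
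\]
We use the standard bounds (see \cite{CIP} for hard and \cite{Gu03} for soft potentials)
\begin{equation}\label{coer}
c|f^\perp|_\nu^2\le\CD(f)\le C|f|_\nu^2,\qquad |\nu_0^{-1}L_\theta f|_\nu^2\le C\CD(f).
\end{equation}
The last one follows from the second by the Cauchy--Schwarz inequality for $\CD$.

\subsection{Estimates on collision operators}

\begin{lemma}\label{lemQ}
Let $\theta$ range over a compact subset of $(0,1/(2\varpi))$. There is a function $\eta(R)$, tending to $0$ as $R\to\infty$, such that:
\begin{itemize}
\item[(i)] $\|Q^+(f,g)\|_*+\|\nu[f]g\|_*\le C\|f\|\|g\|$.
\item[(ii)] If $f$ or $g$ vanishes for $|v|\le R$, then $\|Q^+(f,g)\|_*\le\eta(R)\|f\|\|g\|$.
\item[(iii)] $K_\theta=K_\theta^R+K_\theta'$, where $K^R_\theta$ has a kernel bounded by $C_R$ and supported in $\{|v|,|u|\le R\}$, and $\|K'_\theta f\|_*\le\eta(R)\|f\|$. The splitting does not depend on $\varpi$.
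\end{itemize}
\end{lemma}

\begin{proof}
Conservation of energy gives
\[
m(u')m(v')=m(v)\,e^{-\varpi|u|^2}\frac{\langle v\rangle}{\langle u'\rangle\langle v'\rangle},
\]
and the last fraction is at most $1$. Since $\int|v-u|^\kappa e^{-\varpi|u|^2}\dd u\le C\nu_0(v)$, we obtain (i).

Let $z=u-v$, $z_\parallel=(z\cdot\omega)\omega$ and $z_\perp=z-z_\parallel$. Then
\[
v'=v+z_\parallel=u-z_\perp,\qquad u'=v+z_\perp=u-z_\parallel .
\]
If $|v|$ is large, $|u|\le|v|^{1/2}$ and $\min(|\cos\vartheta|,\sin\vartheta)\ge|v|^{-1/4}$, then $|u'|,|v'|\ge c|v|^{3/4}$, so the fraction is $O(|v|^{-1/2})$. The remaining $(u,\omega)$ contribute $o(\nu_0m)$. Hence
\begin{equation}\label{tail}
Q^+(m,m)=o(\nu_0m)\qquad\text{as }|v|\to\infty .
\end{equation}
For bounded $v$, the condition $\max(|u'|,|v'|)>R$ forces $|u|^2>R^2-|v|^2$. This proves (ii).

For (iii), majorize $B$ by $C|z|^{\kappa-1}|z_\parallel|$. With this majorant, the gain term is symmetric in its two arguments. Use
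\[
\dd z\dd\omega=2|z_\parallel|^{-2}\dd z_\parallel\dd z_\perp,\qquad
|z|^{\kappa-1}\le(|z_\parallel||z_\perp|)^{\frac{\kappa-1}2}.
\]
The power of $|z_\perp|$ is locally integrable in the plane. So $K_\theta$ has a kernel bounded by
\[
C|v-u|^{\frac{\kappa-3}2}+CM_\theta(v)|v-u|^\kappa .
\]
Let $K^R_\theta$ have this kernel restricted to $|v|,|u|\le R$ and $|v-u|\ge1/R$. The remainder is small for large $v$ by \eqref{tail} and $M_\theta=o(m)$. For bounded $v$ it is small by (ii), the decay of $m$, and the integrability of the singularity.
\end{proof}

The maps $\theta\mapsto M_\theta,\mu_\theta$ are smooth with values in $X$. By (i), $\nu_\theta/\nu_0$ and $K_\theta$ are smooth in $\theta$ in the corresponding norms.

\section{Linear steady problem}

In this section
\[
\Omega=\CP\cap\{z_-<x_1<z_+\},\qquad z_\pm\in\Z\cup\{\pm\infty\}.
\]
The functions $\rho(x_1)$, $\theta(x_1)$ are continuous, and $(\rho,\theta)$ takes values in a fixed compact subset of $(0,\infty)\times(0,1/(2\varpi))$. All linear problems carry the condition \eqref{wall} on the wall and an inflow $\fin$ at the finite ends. The constants do not depend on $z_\pm$. Problems on $Y$ are included, as periodic problems on $\CP$.

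\subsection{A priori $L^\infty$ estimate}

\begin{lemma}\label{lemT}
Let $c\nu_0\le\sigma(x,v)\le C\nu_0$. The problem $v\cdot\na_xf+\sigma f=s$ has a unique solution in $X$, and
\[
\|f\|\le C(\|s\|_*+\|\fin\|).
\]
If $s\ge0$ and $\fin\ge0$, then $f\ge0$. For $\fin=0$ we write $f=\CT s$. The operator $\CT$ depends smoothly, in norm, on $\sigma/\nu_0\in L^\infty$ and $\theta\in L^\infty$.
\end{lemma}

\begin{proof}
Following \cite{DHWZ}, divide the equation by $\nu_0$ and put $\hat v=v/\nu_0$. Let $\hat t\in[0,\infty]$ be the time at which $x-t\hat v$ leaves $\Omega$, and let $x_b$ be the exit point. Set
\[
I(t)=\int_0^t\frac\sigma{\nu_0}(x-t'\hat v,v)\dd t'\ \ge\ ct .
\]
A function $f\in X$ solves the problem if and only if
\[
f=Ts+E_0\fin+E\phi,\qquad \phi=\CJ f,
\]
where
\[
Ts=\int_0^{\hat t}e^{-I(t)}\frac s{\nu_0}(x-t\hat v,v)\dd t,\qquad
E\phi=\Fi_{\{x_b\in\Gamma\}}e^{-I(\hat t)}\mu_{\theta(x_b)}(v)\phi(x_b),
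\]
and $E_0\fin=e^{-I(\hat t)}\fin(x_b,v)$ if $x_b$ lies on an end, and $0$ otherwise. Infinite rays give no boundary term. Since $I(t)\ge ct$, we have $\|Ts\|\le C\|s\|_*$. Also $\|E_0\fin\|\le\|\fin\|$ and $\|E\phi\|\le C\|\phi\|_{L^\infty}$.

It remains to solve $\phi=\CJ E\phi+\CJ(Ts+E_0\fin)$. Write $v=r\omega$ with $|\omega|=1$. The point $x_b$ depends only on $\omega$, and
\[
\int_0^\infty\mu_\theta\,r^3\dd r=\frac1\pi\quad\text{for every }\theta,\qquad
\int_{\omega\cdot n>0}\omega\cdot n\dd\omega=\pi .
\]
So $\CJ E$ would have norm at most $1$ on $L^\infty$ without the factor $e^{-I}$. The wall satisfies a uniform interior ball condition. Hence $I(\hat t)\ge c$ whenever $x,x_b\in\Gamma$, $\omega\cdot n(x)\ge\frac12$ and $1\le r\le2$. Therefore $\CJ E$ has norm at most $1-c$, and
\begin{equation}\label{Tform}
\CT=T+E(1-\CJ E)^{-1}\CJ T .
\end{equation}
All the operators involved preserve positivity. Finally, $k$ derivatives of $e^{-I(t)}$ with respect to $\sigma/\nu_0$ are bounded by $t^ke^{-ct}$, which gives the smoothness.
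\end{proof}

From now on $\sigma=\rho\nu_\theta$ and $K=\rho K_\theta$, unless stated otherwise. For $0\le\lambda\le1$ we consider
\begin{equation}\label{lin}
v\cdot\na_xf+\sigma f-\lambda Kf=s .
\end{equation}

\begin{lemma}\label{lemInf}
Every solution $f\in X$ of \eqref{lin} satisfies
\[
\|f\|\le C\big(\|s\|_*+\|\fin\|+[f]\big).
\]
\end{lemma}

\begin{proof}
Put $d=\|s\|_*+\|\fin\|$, $\Pi(x)=\int|f|\dd v$ and $g_R=\Fi_{\{|v|\le R\}}\Pi$. By Lemmas \ref{lemQ}(iii) and \ref{lemT}, for every $R$,
\begin{equation}\label{pt}
|f|\le C\big(d+\eta(R)\|f\|\big)m+C_R\CT g_R .
\end{equation}
One fixed large $R$ gives $\|f\|\le C(d+\|\Pi\|_{L^\infty})$.

Now let $R$ be free again and integrate \eqref{pt} in $v$. By \eqref{Tform},
\[
\|\Pi\|_{L^\infty}\le Cd+C\eta(R)\|\Pi\|_{L^\infty}+C_R\sup_{x\in\bar\Omega}\int Tg_R\dd v .
\]
For $|v|\le R$ the speeded and the physical times are comparable. Thus, for any $t_0>0$,
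\[
\int Tg_R\dd v\le\int_0^\infty e^{-c_Rt}\int_{|v|\le R}\Pi(x-tv)\dd v\dd t
\le C_Rt_0\|\Pi\|_{L^\infty}+C_{R,t_0}[f].
\]
For $t\ge t_0$ we changed variables $v\mapsto x-tv$, which bounds the inner integral by $Ct^{-3}(1+Rt)^3[f]$. Choose $R$ large and then $t_0$ small.
\end{proof}

\subsection{Compactness and solvability}
Consider solutions $f_k$ of \eqref{lin}, with a fixed $\lambda$, on domains whose ends converge in $\Z\cup\{\pm\infty\}$. Suppose that the coefficients converge locally uniformly and that $\|f_k\|+\|s_k\|_*\le C$. By Green's formula, weak-$*$ convergence of $f_k$ and $s_k$ implies weak-$*$ convergence of the traces. So the equation and the boundary conditions pass to the limit.

\begin{lemma}\label{lemC}
In this situation, assume that $f_k\rightharpoonup0$ weakly-$*$, that $s_k\to0$ in $L^1_{\rm loc}$, and that the inflow vanishes at each end that stays finite. Then $\int_{|x_1|<Z}\int|f_k|\dd v\dd x\to0$ for every $Z$.
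\end{lemma}

\begin{proof}
Both $f_k$ and $v\cdot\na_xf_k$ are bounded in $L^2_{\rm loc}$. By the averaging lemma \cite{GLPS}, $\int f_k\zeta(v)\dd v\to0$ in $L^2_{\rm loc}$ for each bounded $\zeta$ of compact support. Apply Lemma \ref{lemQ}(iii) to the limit of the operators $K$, and approximate the bounded kernel in $L^1_{\rm loc}$ by finite sums of products $\zeta_1(x,v)\zeta_2(u)$. This shows that $g_k:=\lambda Kf_k+s_k\to0$ in $L^1_{\rm loc}$. Also $|g_k|\le C\nu_0m$.

Multiply $v\cdot\na_x|f_k|+\sigma|f_k|\le|g_k|$ by $\varphi=e^{-\alpha|x_1|}$, with $0<\alpha\le1$, and integrate. The wall term has the good sign by \eqref{wall}. The inflow terms tend to $0$. Hence
\[
\iint\varphi\,\sigma|f_k|\le o(1)+\alpha\iint\varphi\,|v||f_k| .
\]
Given $R$, choose $\alpha$ so small that $\alpha|v|\le\sigma/2$ for $|v|\le R$. Since $\alpha\int\varphi\dd x\le C$, we get
\[
\limsup_k\iint e^{-|x_1|}\nu_0|f_k|\le C\int_{|v|>R}|v|\,m\dd v .
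\]
Let $R\to\infty$, and recall that $|f_k|\le Cm$.
\end{proof}

\begin{lemma}\label{lemF}
On $\Omega_N$ and on $Y$, the operator $1-\CT K$ is Fredholm of index zero in $X$.
\end{lemma}

\begin{proof}
Fix $\lambda\in[0,1]$. Let $f_k$ be bounded in $X$, with $r_k=f_k-\lambda\CT Kf_k\to0$. Then $f_k-r_k$ solves \eqref{lin} with source $\lambda Kr_k\to0$ and zero inflow. A subsequence converges weakly-$*$ to a solution $f$ of the homogeneous problem. Lemmas \ref{lemC} and \ref{lemInf}, applied to $f_k-r_k-f$, show that $f_k\to f$ in $X$.

So $1-\lambda\CT K$ has closed range and a finite-dimensional kernel for every $\lambda$. The index is constant along a continuous path of semi-Fredholm operators \cite[Ch.~IV, \S5]{Ka}, and it is zero at $\lambda=0$.
\end{proof}

\section{Cell problem}

In this section $\rho$ and $\theta$ are constants, except in Lemma \ref{lemW}, and $M=M_\theta$. By a \emph{half-medium} we mean a domain $\Omega$ with exactly one finite end.

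\subsection{The corrector}

\begin{lemma}\label{lemE}
Let $f=(g_0+\mathbf g\cdot v+g_4|v|^2)M$, with locally bounded coefficients, satisfy $v\cdot\na_xf=0$ and \eqref{wall}. On $\CP$, $f$ is a constant multiple of $M$. On a half-medium with zero inflow, $f=0$.
\end{lemma}

\begin{proof}
Comparing powers of $v$ gives $\na g_0=\na g_4=0$ and $\na\mathbf g+\na\mathbf g^T=0$. So $\mathbf g$ is locally a rigid motion. Such a field vanishes on a connected component once it vanishes on a piece of a surface.

On $\gamma_-$, the quotient $f/M$ does not depend on $v$. Hence $\mathbf g=0$ and $g_4=0$ on $\Gamma$, which proves the first claim. Since $\CP$ is connected, each component of a half-medium contains in its boundary an open piece of the end. There all the coefficients vanish.
\end{proof}

Let $\frac1{4\theta}<\varpi'<\frac1{2\theta}$, so that $X_{\varpi'}$ decays fast enough for \eqref{coer}. Suppose that $f\in X_{\varpi'}$ solves $v\cdot\na_xf+\rho L_\theta f=s$ on $Y$. Let $\phi_f(x)$ be the value of $f/M$ on $\gamma_-$. By \eqref{wall}, it is the mean of $f/M$ on $\gamma_+$ with weight $Mv\cdot n$. Green's formula gives
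\begin{equation}\label{energy}
\rho\int_Y\CD(f)\dd x+\frac12\int_{\gamma_+/\Z e_1}\Big(\frac fM-\phi_f\Big)^2M\,v\cdot n\dd v\dd S=\int_Y\!\int\frac{fs}M\dd v\dd x .
\end{equation}

\begin{lemma}\label{lemChi}
The problem
\begin{equation}\label{cell}
v\cdot\na_x\chi+\rho L_\theta\chi=-v_1M\ \text{ on }Y,\qquad \chi|_{\gamma_-}=\mu_\theta\CJ\chi,\qquad\int_Y\!\int\chi=0
\end{equation}
has a unique solution in $X_{\varpi'}$. It does not depend on $\varpi'$, and it is smooth in $(\rho,\theta)$ with values in $X_{\varpi'}$. The number $A(\rho,\theta)=-\{v_1\chi\}_z$ is independent of $z$ and positive.
\end{lemma}

\begin{proof}
By \eqref{energy} and Lemma \ref{lemE}, the kernel of $1-\CT K$ is $\R M$. Let $\mathsf l(f)=\int_Y\int\sigma f$. Conservation of mass gives
\[
\mathsf l(\CT s)=\int_Y\!\int s,\qquad \mathsf l\big((1-\CT K)f\big)=0 .
\]
Hence the operator $f\mapsto(1-\CT K)f+(\int_Y\int f)M$ is injective. By Lemma \ref{lemF} it is invertible. Let $\chi$ be the preimage of $\CT(-v_1M)$. Applying $\mathsf l$ shows that $\int_Y\int\chi=0$, so $\chi$ solves \eqref{cell}. The operator and the right-hand side are smooth in $(\rho,\theta)$, and so is $\chi$. Uniqueness shows that $\chi$ does not depend on $\varpi'$.

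Conservation of mass shows that $A$ is independent of $z$. It equals the left-hand side of \eqref{energy} for $f=\chi$. If $A=0$, then Lemma \ref{lemE} applies to $x_1M+\chi$. This is impossible because $\chi$ is periodic.
\end{proof}

Rescaling $v$ by $\sqrt\theta$ turns \eqref{cell} into \eqref{cell1} with $\delta=\rho\theta^{(\kappa-1)/2}$. Thus $A=\sqrt\theta\,a(\delta)$. Define
\[
\chi^*(x,v;\rho,\theta)=\frac{\chi(x,-v)}{M(v)},\qquad D(z;\rho,\theta)=\{v_1\chi^*\pa_\theta M\}_z,\qquad \bar D=\int_0^1D\dd z .
\]
We may take $\varpi'$ as close to $1/(2\theta)$ as we like. So $\chi^*$ and its derivatives in $(\rho,\theta)$ are $O(e^{\varpi|v|^2/2})$, locally uniformly in $(\rho,\theta)$. In particular they can be integrated against elements of $X_\varpi$. From the definitions,
\begin{equation}\label{AD}
\{v_1\chi^*M\}_z=A,\qquad \bar D=\frac A\theta\,\big(1-\beta(\delta)\big).
\end{equation}
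With $\varrho=p/\Theta$, the differential equation in \eqref{darcy} therefore reads
\begin{equation}\label{darcy2}
A(\varrho,\Theta)\varrho'+\varrho\,\bar D(\varrho,\Theta)\,\Theta'=-J .
\end{equation}

\subsection{A flux identity and a Liouville theorem}

\begin{lemma}\label{lemW}
Let $\rho(x_1)$ and $\theta(x_1)$ be Lipschitz. Let $f$ be locally in $X$ and solve $v\cdot\na_xf+\rho L_\theta f=s$ with \eqref{wall}, where $s/\nu_0$ is locally in $X$. Evaluate $\chi^*$ at the parameters $(\rho(x_1),\theta(x_1))$. Then $W(z)=\{v_1\chi^*f\}_z$ is locally Lipschitz, and
\begin{equation}\label{W}
W'=-\{v_1f\}_z+\{\chi^*s\}_z+\big\{v_1f\,(\rho'\pa_\rho\chi^*+\theta'\pa_\theta\chi^*)\big\}_z .
\end{equation}
\end{lemma}

\begin{proof}
For frozen parameters, replacing $v$ by $-v$ in \eqref{cell} gives
\[
v\cdot\na_x\chi^*=\rho M^{-1}L_\theta(M\chi^*)-v_1 .
\]
Use the product rule on $\chi^*f$ and integrate in $v$. The two collision terms cancel by the symmetry of $L_\theta$. All integrals converge absolutely, since $|\chi^*(v')|\le Ce^{\varpi(|v|^2+|u|^2)/2}$. So the divergence of $\int v\chi^*f\dd v$ is the integrand of the right-hand side of \eqref{W}.

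On $\gamma_+$, the function $\chi^*$ equals $\phi_\chi(x)$. Also $\int_{v\cdot n<0}\chi^*\mu_\theta|v\cdot n|\dd v=\phi_\chi(x)$. By \eqref{wall}, at each point of the wall,
\[
\int\chi^*f\,v\cdot n\dd v=\phi_\chi\CJ f-\phi_\chi\CJ f=0 .
\]
Green's formula with test functions of $x_1$ now gives \eqref{W}.
\end{proof}

\begin{lemma}\label{lemL}
Let $\Omega$ be $\CP$ or a half-medium, and let $\varpi<1/(2\theta)$. Let $f=\psi(x_1)M+h$, with $\psi'\in L^\infty$ and $h\in X_\varpi$. Suppose that $v\cdot\na_xf+\rho L_\theta f=0$ with \eqref{wall} and zero inflow, and that $\{v_1f\}_z=0$. Then $f$ is a constant multiple of $M$. On a half-medium, $f=0$.
\end{lemma}

\begin{proof}
By \eqref{W}, $W$ is constant. By \eqref{AD}, $W=A\psi+O(\|h\|)$. Hence $\psi$ is bounded and $f\in X_\varpi$.

Take $\varpi'\in(\frac1{4\theta},\frac1{2\theta})$. In Lemma \ref{lemQ}(iii), choose $R$ so that $\CT\rho K_\theta'$ has norm at most $\frac12$ on both $X_\varpi$ and $X_{\varpi'}$. Since $K^R_\theta f$ is bounded and compactly supported in $v$,
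\[
f=(1-\CT\rho K_\theta')^{-1}\CT\rho K_\theta^Rf\in X_{\varpi'} .
\]

The function $H(z)=\frac12\{v_1f^2/M\}_z$ is therefore bounded. The wall term has the sign it has in \eqref{energy}, so
\begin{equation}\label{H}
H'\le-\rho\{fL_\theta f/M\}_z\le0 .
\end{equation}
In particular $\int_\Omega\CD(f)\dd x<\infty$.

Consider the translates $f(\cdot+ke_1)$ as $k$ tends to an infinite end. A subsequence converges weakly-$*$ to a solution $f_\infty$ on $\CP$. By Lemma \ref{lemC}, applied to the difference, the convergence is strong on each cell. Thus $\CD(f_\infty)=0$, and $f_\infty$ is a multiple of $M$ by Lemma \ref{lemE}. It follows that the monotone function $H$ tends to $0$ at every infinite end.

The inflow vanishes, so $H\le0$ at a finite left end and $H\ge0$ at a finite right end. In all cases \eqref{H} gives $\CD(f)=0$. Lemma \ref{lemE} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
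The solvability of \eqref{cell1} and the smoothness of $a$ and $\beta$ follow from Lemma \ref{lemChi}. Let $\theta=1$ and $\rho=\delta$. By \eqref{energy} and \eqref{coer},
\begin{equation}\label{diss}
\int_Y|\chi^\perp|_\nu^2\dd x\le\frac{Ca}\delta,\qquad \int_Y|\nu_0^{-1}\delta L_1\chi|_\nu^2\dd x\le C\delta a .
\end{equation}

\medskip
\noindent\emph{Step 1. Large $\delta$.}
Take a curve in $\CP$ from a point $x$ to $x+e_1$, together with its translates, and mollify its tangent measure. This gives a smooth periodic field $\xi$, supported away from $\Gamma$, with $\operatorname{div}\xi=0$ and $\int_Y\xi_1=1$. Testing \eqref{cell1} with $\xi\cdot v$ gives
\[
1=\int_Y\!\int\chi\,v\otimes v:\na\xi=\int_Y\!\int\chi^\perp\,v\otimes v:\na\xi\le C\sqrt{a/\delta}.
\]
Hence $a\ge c\delta$. Since $v_1(|v|^2-5)M$ is orthogonal to the kernel of $L_1$, we also have $|a\beta|\le C\sqrt{a/\delta}$. Thus $|\beta|\le C/\delta$.

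\medskip
\noindent\emph{Step 2. Lower bound on $a$ for $\delta\le1$.}
Let $f=x_1M+\chi$. For a polynomial $P$ and $\omega\in\Sp$, put
\[
q_P(x,\omega)=\int_0^\infty P(r)\,r^3f(x,r\omega)\dd r .
\]
By \eqref{cell1} and \eqref{diss},
\begin{equation}\label{q}
\omega\cdot\na_xq_P=S_P:=-\delta\int_0^\infty P(r)\,r^2(L_1\chi)(x,r\omega)\dd r,\qquad
\|S_P\|_{L^2(Y\times\Sp)}^2\le C\delta a .
\end{equation}
Let $\phi=x_1+\phi_\chi$, so that $\phi(y+e_1)=\phi(y)+1$ on $\Gamma$. Take $P=1$ and $c_0=\int_0^\infty r^3M\dd r$. Then $q_1=c_0\phi$ on $\gamma_-$. By \eqref{energy}, the integral of $|q_1-c_0\phi|^2\,\omega\cdot n$ over one period of $\gamma_+$ is at most $Ca$.

Let $U_0,\dots,U_k$ be the patches of Lemma \ref{lemG}(ii). On the chord from $y\in U_i$ to $y'\in U_{i+1}$, with direction $\omega$,
\[
c_0|\phi(y')-\phi(y)|\le|q_1(y',\omega)-c_0\phi(y')|+\int_{[y,y']}|S_1| .
\]
On these chords the measure $|\omega\cdot n|\dd\omega\dd S$ is comparable to $\dd S(y)\dd S(y')$. Squaring and integrating, we find that the means of $\phi$ on $U_i$ and $U_{i+1}$ differ by at most $C\sqrt a$. The means on $U_0$ and $U_k=U_0+e_1$ differ by $1$. Hence $a\ge c$.

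\medskip
\noindent\emph{Step 3. Bound on $\beta$ for $\delta\le1$.}
Take $P=r^2-4$ and write $q=q_P$, $S=S_P$. Since $\int_0^\infty(r^2-4)r^3M\dd r=0$, the function $q$ is periodic and vanishes on $\gamma_-$. By \eqref{coef},
\begin{equation}\label{half}
a\Big(\beta-\frac12\Big)=\frac12\int_Y\!\int_{\Sp}\omega_1\,q\dd\omega\dd x .
\end{equation}
Let $\ell(x,\omega)$ be the distance from $x$ to the wall in the direction $-\omega$. Norms in this step are taken on $Y\times\Sp$. Integrating \eqref{q} from the wall gives, for every $R>0$,
\begin{equation}\label{short}
\|q\Fi_{\{\ell\le R\}}\|_{L^2}\le R\|S\|_{L^2},\qquad
\|q\Fi_{\{\ell\le R\}}\|_{L^1}\le\|\min(\ell,R)\|_{L^2}\|S\|_{L^2}.
\end{equation}
For the second bound we used Fubini's theorem and the symmetry $\omega\mapsto-\omega$.

The component of $f$ in the kernel of $L_1$ contributes to $q(x,\cdot)$ an affine function of $\omega$. The rest of $q$ has $L^2$ norm at most $C\sqrt{a/\delta}$, by \eqref{diss}. The complement of $\CP$ contains a ball in each period. So there is $R_0$ such that, for each $x$, the set $\{\omega:\ell\le R_0\}$ has measure at least $c$. The $L^2$ norm of an affine function on such a set controls its $L^2$ norm on $\Sp$, uniformly in the set. The first bound in \eqref{short} therefore gives
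\[
\|q\|_{L^2}\le C\sqrt{a/\delta}.
\]

Let $\tau(t)$ be the measure of $\{\ell>t\}$. In \eqref{half}, use the second bound of \eqref{short} on $\{\ell\le1/\delta\}$ and the Cauchy--Schwarz inequality on its complement. Since $a\ge c$,
\[
\Big|\beta-\frac12\Big|^2\le C\delta\int_0^{1/\delta}t\,\tau(t)\dd t+\frac C\delta\,\tau(1/\delta).
\]
By Lemma \ref{lemG}(i), the right-hand side is bounded. For a pipe it is $O(\delta\log(2/\delta))$. This proves \eqref{bounds} and the limit of $\beta$.

\medskip
\noindent\emph{Step 4. The limit problem.}
Write \eqref{darcy} as
\begin{equation}\label{logp}
(\log p)'=\beta\,\frac{\Theta'}\Theta-J\,\frac{\sqrt\Theta}{p\,a},
\end{equation}
and let $\Lambda=\sup|\beta|\int_0^1|\Theta'|/\Theta$. The last term of \eqref{logp} has a fixed sign. Integrating from $y=0$ and from $y=1$, we see that every solution satisfies
\[
e^{-\Lambda}\min(p_0,p_1)\le p\le e^\Lambda\max(p_0,p_1).
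\]
Freeze the dependence of the right-hand side of \eqref{logp} on $p$ outside this interval. The same bound holds for the modified equation. Its solution with $p(0)=p_0$ exists on $[0,1]$ for every $J$. The value $\log p(1)$ is continuous and strictly decreasing in $J$, and tends to $\mp\infty$ as $J\to\pm\infty$. So exactly one $J$ gives $p(1)=p_1$. \qed

\section{Nonlinear problem in a long channel}

Throughout this section the domain is $\Omega_N$, and $M$ stands for $M_{\theta(x_1)}$.

\subsection{Uniform estimate of the distance to local equilibrium}
Let $f\in X$ have inflow $\alpha_0M$ at $x_1=0$ and $\alpha_NM$ at $x_1=N$, where $\alpha_0,\alpha_N\in\R$. Let $\psi$ be the continuous function, affine between consecutive integers, with
\begin{equation}\label{psi}
\psi(0)=\alpha_0,\qquad\psi(N)=\alpha_N,\qquad\psi(k)=\frac1{|Y|}\int_{Y_k}\!\int f\dd v\dd x\quad(0<k<N).
\end{equation}
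We set
\[
h=f-\psi M,\qquad G=\|\psi'\|_{L^\infty}+\|h\|,\qquad j(z)=\{v_1f\}_z=\{v_1h\}_z .
\]

\begin{proposition}\label{propG}
Let $(\rho,\theta)$ take values in a compact set as in Section 3, with $|\rho'|+|\theta'|\le\Lambda\vep$. There are $C$ and $N_1$, depending on the coefficients only through that set and $\Lambda$, with the following property. If $N\ge N_1$ and $f$, as above, solves $v\cdot\na_xf+\rho L_\theta f=s$ with \eqref{wall}, then
\begin{equation}\label{G}
G\le C\big(\|s\|_*+\|j\|_{L^\infty}+\vep\|\psi\|_{L^\infty}\big).
\end{equation}
\end{proposition}

\begin{proof}
Otherwise there is a sequence of coefficients and solutions with $N\to\infty$ and $G=1$, for which the bracket in \eqref{G} tends to $0$. The function $h$ satisfies \eqref{wall}, has zero inflow, and solves
\begin{equation}\label{heq}
v\cdot\na_xh+\rho L_\theta h=s-\psi'v_1M-\psi\theta'v_1\pa_\theta M .
\end{equation}
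By Lemma \ref{lemInf}, $\|h\|\le C(\|\psi'\|_{L^\infty}+[h])+o(1)$. Since $G=1$, after an integer translation we have
\begin{equation}\label{nonzero}
\|\psi'\|_{L^\infty(0,1)}+\int_{Y_0}\!\int|h|\dd v\dd x\ge c .
\end{equation}

Pass to a subsequence. The domains converge to $\CP$ or to a half-medium. The coefficients converge locally uniformly to constants,  and $h\rightharpoonup h_\infty$ weakly-$*$. Let $z_0$ be the finite end if there is one, and $z_0=0$ otherwise. We may assume that $\psi-\psi(z_0)$ converges to some $\psi_\infty$, and that $\psi'\to\psi_\infty'$ on each cell.

By \eqref{heq}, the function $f_\infty=\psi_\infty M+h_\infty$ solves the homogeneous equation with \eqref{wall}. Its inflow and its mass flux vanish. By Lemma \ref{lemL}, $f_\infty=\alpha M$ for a constant $\alpha$, and $\alpha=0$ on a half-medium. Since $\int M\dd v=1$, the last relation in \eqref{psi} passes to the limit. It gives $\psi_\infty(k)=\alpha$ at all interior integers. As $\psi_\infty(z_0)=0$, we conclude that $\psi_\infty=0$ and $h_\infty=0$.

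The right-hand side of \eqref{heq} now tends to $0$ locally. Lemma \ref{lemC} gives $h\to0$ in $L^1(Y_0\times\R^3)$. This contradicts \eqref{nonzero}.
\end{proof}

\subsection{A priori estimates on the nonlinear problem}
Let $(\varrho,J)$ solve \eqref{darcy2}, and put $\rho(x_1)=\varrho(\vep x_1)$, so that $\mathcal M_N=\rho M$. In the next two propositions, the constants depend on the profile only through positive upper and lower bounds for $\varrho$ and $\Theta$, and bounds for $\|\varrho\|_{C^1}$ and $\|\Theta\|_{C^2}$.

\begin{proposition}\label{propA}
There are $r_0,C_0>0$ such that, for large $N$, every solution of \eqref{BE}, \eqref{wall}, \eqref{ends} with $\|F-\rho M\|\le r_0$ satisfies \eqref{main}.
\end{proposition}

\begin{proof}
Write $F=\psi M+h$ as in \eqref{psi}. Then $|\psi-\rho|+\|h\|\le C(r_0+\vep)$, and $j=j_N$ is constant. Since $L_\theta M=0$,
\begin{equation}\label{exact}
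v\cdot\na_xF+\psi L_\theta F=Q(h,h).
\end{equation}

\medskip
\noindent\emph{Step 1. $G=O(\vep)$.}
Rewrite \eqref{exact} as
\[
v\cdot\na_xF+\rho L_\theta F=s:=(\rho-\psi)L_\theta h+Q(h,h),\qquad \|s\|_*\le C(r_0+\vep)G .
\]
Integrate \eqref{W} over $(0,N)$. Since $W$ is bounded, we get $|j|\le C(\vep+\|s\|_*)$. Proposition \ref{propG} gives $G\le C\vep+C(r_0+\vep)G$. For small $r_0$ and $\vep$, therefore, $G\le C\vep$.

\medskip
\noindent\emph{Step 2. The equation for $\psi$.}
Apply Lemma \ref{lemW} directly to \eqref{exact}, with the parameters $(\psi,\theta)$. Now $\psi'$, $\theta'$ and $h$ are $O(\vep)$, and the source is $O(\vep^2)$. Differentiating the first identity of \eqref{AD} in the parameters gives
\[
\{v_1M\pa_\rho\chi^*\}_z=\pa_\rho A,\qquad\{v_1M\pa_\theta\chi^*\}_z=\pa_\theta A-D .
\]
Hence
\[
W=\psi A+O(\vep),\qquad W'=-j+\psi\psi'\pa_\rho A+\psi\theta'(\pa_\theta A-D)+O(\vep^2).
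\]
Subtracting the derivative of $\psi A(\psi,\theta)$, we find
\begin{equation}\label{almost}
A\psi'+\psi\theta'D=-j+r'+O(\vep^2),\qquad r=O(\vep).
\end{equation}

The function $D_1(z;\rho,\theta)=\int_0^z(D-\bar D)\dd z'$ is periodic in $z$ and smooth in the parameters. Since $\theta''=O(\vep^2)$,
\[
\big(\psi\theta'D_1(z;\psi,\theta)\big)'=\psi\theta'(D-\bar D)+O(\vep^2),\qquad \psi\theta'D_1=O(\vep).
\]
So \eqref{almost} also holds with $\bar D$ in place of $D$. In the variable $y=\vep z$ it becomes
\begin{equation}\label{almost2}
A(\psi,\Theta)\pa_y\psi+\psi\bar D(\psi,\Theta)\Theta'=-Nj+\pa_yr_1+r_2,\qquad |r_1|+|r_2|\le C\vep .
\end{equation}

\medskip
\noindent\emph{Step 3. Comparison with the limit.}
Let $\CA(\alpha,y)=\int_1^\alpha A(\alpha',\Theta(y))\dd\alpha'$, and put $w=\CA(\psi,y)-\CA(\varrho,y)$. Since $A>0$, the quantities $|w|$ and $|\psi-\varrho|$ are comparable. Also $w(0)=w(1)=0$. The function $\pa_y\CA(\alpha,y)-\alpha\bar D(\alpha,\Theta)\Theta'$ is locally Lipschitz in $\alpha$. Subtracting \eqref{darcy2} from \eqref{almost2} therefore gives
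\[
(w-r_1)'=\mathsf c(y)\,w-(Nj-J)+r_2,\qquad |\mathsf c|\le C .
\]
By Lemma \ref{lemO}, $|\psi-\varrho|+|Nj-J|\le C\vep$. Together with Step 1, this is \eqref{main}.
\end{proof}

For $e\in X$ we write $Q_ef=Q(e,f)+Q(f,e)$.

\begin{proposition}\label{propB}
For large $N$ and every $e$ with $\|e\|\le C_0\vep$, the operator $1-\CT(K+Q_e)$ is invertible in $X$. Its inverse has norm at most $CN^2$.
\end{proposition}

\begin{proof}
Suppose that $f\in X$ satisfies \eqref{wall}, has zero inflow, and solves
\[
v\cdot\na_xf+\rho L_\theta f=Q_ef+s .
\]
Write $f=\psi M+h$ as in \eqref{psi}, so that $\psi(0)=\psi(N)=0$. We have
\[
Q_ef=-\psi L_\theta e+Q_eh,\qquad \|Q_eh\|_*\le C\vep G .
\]
The term $Q_ef$ has zero mass. So $j(z)=j_0+O(N\|s\|_*)$ for a constant $j_0$. For large $N$, Proposition \ref{propG} gives
\begin{equation}\label{B1}
G\le C\big(\vep\|\psi\|_{L^\infty}+|j_0|+N\|s\|_*\big).
\end{equation}

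In Lemma \ref{lemW} we have $W=A\psi+O(G)$ and
\[
W'=-j_0+\vep\,\mathsf c(z)\psi+O\big(\vep G+N\|s\|_*\big).
\]
Here
\[
\vep\,\mathsf c=\{v_1M(\rho'\pa_\rho\chi^*+\theta'\pa_\theta\chi^*)\}_z-\{\chi^*L_\theta e\}_z,
\]
so $|\mathsf c|\le C$. Apply Lemma \ref{lemO} to $w=A\psi$ in the variable $y=\vep z$. It gives
\begin{equation}\label{B2}
\|\psi\|_{L^\infty}+N|j_0|\le C\big(G+N^2\|s\|_*\big).
\end{equation}
By \eqref{B1} and \eqref{B2}, $G\le C\vep G+CN\|s\|_*$. Hence $\|f\|\le CN^2\|s\|_*$ for large $N$.

If $g-\CT(K+Q_e)g=r$, then $f=g-r$ solves the above problem with $s=(K+Q_e)r$. Thus $\|g\|\le CN^2\|r\|$. For $e=0$, Lemma \ref{lemF} now gives invertibility. The bound holds uniformly along $\lambda e$, $0\le\lambda\le1$, so the method of continuity gives the general case.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
For $0\le t\le1$, the functions $\Theta_t(y)=\Theta(ty)$ and $\varrho_t(y)=\varrho(ty)$ solve \eqref{darcy2} with flux $tJ$. Use their end values as reservoir data. Propositions \ref{propA} and \ref{propB} hold for all these profiles with the same constants. Fix $N$ large enough for both, and such that $C_0\vep\le r_0/2$. A subscript $t$ refers to the profile $(\varrho_t,\Theta_t)$.

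\medskip
\noindent\emph{Existence.}
The function $F=\mathcal M_{N,t}+e$ solves the problem with parameter $t$ if and only if
\[
\Psi(t,e):=e-\CT_t\big(K_te+Q(e,e)-v_1\pa_{x_1}\mathcal M_{N,t}\big)=0 .
\]
The map $\Psi$ is quadratic in $e$. By Lemmas \ref{lemQ} and \ref{lemT}, it is continuous in $t$, uniformly on bounded sets. Its derivative in $e$ is $1-\CT_t(K_t+Q_e)$. By Proposition \ref{propB}, this has an inverse of norm at most $CN^2$ whenever $\|e\|\le C_0\vep$.

The contraction principle now gives a number $t_*>0$, depending on $N$ but not on $t$, with the following property. If $\Psi(t,e)=0$, $\|e\|\le C_0\vep$ and $|t'-t|\le t_*$, then $\Psi(t',\cdot)$ has a zero within distance $r_0/2$ of $e$. By Proposition \ref{propA}, this zero again has norm at most $C_0\vep$. At $t=0$ the data are those of a global Maxwellian, and $\Psi(0,0)=0$. After finitely many steps we reach $t=1$. Proposition \ref{propA} gives \eqref{main}.

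\medskip
\noindent\emph{Uniqueness.}
Let $\mathcal M_N+e_1$ and $\mathcal M_N+e_2$ be solutions with $\|e_i\|\le r_0$. By Proposition \ref{propA}, $\|e_i\|\le C_0\vep$. The difference $e_1-e_2$ lies in the kernel of $1-\CT(K+Q_e)$ with $e=(e_1+e_2)/2$. It vanishes by Proposition \ref{propB}.

\medskip
\noindent\emph{Positivity.}
Write $F=F_+-F_-$ with $F_\pm=\max(\pm F,0)$. By \eqref{main}, $\nu[F]\ge c\nu_0$ for large $N$. Also $F_-$ vanishes for $|v|\le R_N$, where $R_N\to\infty$. We have
\[
v\cdot\na_xF+\nu[F]F=Q^+(F,F)\ge-Q^+(F_-,F_+)-Q^+(F_+,F_-),
\]
and the inflow is nonnegative. Lemma \ref{lemT} with $\sigma=\nu[F]$ and Lemma \ref{lemQ}(ii) give $\|F_-\|\le C\eta(R_N)\|F_-\|$. Hence $F_-=0$ for large $N$.

\medskip
Finally, by Step 4 of Section 4.3, the solutions of \eqref{darcy} obey uniform bounds when $(p_0,p_1)$ ranges over a compact set. So all the constants are uniform on such sets. \qed

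\subsection{Proof of Corollary \ref{cor}}
The value $p_*$ is well defined because $\beta$ is bounded. Differentiating \eqref{logp} in $J$ shows that $\pa_Jp(1)<0$. So $J$ is a $C^1$ function of $p_1$ near $p_*$, with $J(p_*)=0$ and $J'(p_*)<0$. By \eqref{main}, $j_N$ has opposite signs at $p_1=p_*\pm C/N$, if $C$ is large enough and $N$ is large.

For fixed $N$, the contraction argument of Section 5.3 and uniqueness show that $F$ depends continuously on $p_1$. So does $j_N$, which therefore vanishes at an intermediate value.

For $J=0$, equation \eqref{logp} gives
\[
\log\frac{p_*}{p_0}=\int_0^1\beta(\delta)\,\frac{\Theta'}\Theta\dd y,\qquad e^{-\Lambda}\le\frac p{p_0}\le e^\Lambda .
\]
Thus $\delta$ tends uniformly to $0$ or to $\infty$ together with $p_0$. The two limits follow from Theorem \ref{thm1}. \qed

\section{Appendix}

\subsection{A two-point lemma}

\begin{lemma}\label{lemO}
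Let $w\in C([0,1])$ with $w(0)=w(1)=0$, and let $\alpha\in\R$. Suppose that
\[
(w+r_1)'=\mathsf c\,w-\alpha+r_2
\]
in the sense of distributions, with $r_1,r_2\in L^\infty$ and $|\mathsf c|\le\Lambda$. Then
\[
\|w\|_{L^\infty}+|\alpha|\le C_\Lambda\big(\|r_1\|_{L^\infty}+\|r_2\|_{L^\infty}\big).
\]
\end{lemma}

\begin{proof}
The function $V=w+r_1$ has a Lipschitz representative, and $|V(0)|,|V(1)|\le\|r_1\|_{L^\infty}$. With $\varphi(y)=\exp(-\int_0^y\mathsf c)$ we have
\[
(\varphi V)'=-\alpha\varphi+\varphi\,(r_2-\mathsf c\,r_1),\qquad e^{-\Lambda}\le\varphi\le e^\Lambda .
\]
Integration over $(0,1)$ bounds $\alpha$. Integration over $(0,y)$ then bounds $V$.
\end{proof}

\subsection{Free paths and chords}
A \emph{chord} is an open straight segment in $\CP$ whose two ends lie on $\Gamma$ and which is transversal to $\Gamma$ at both ends. Segments and balls are understood in the lift to $\R^3$. The first bound below, and its Fourier proof, go back to Bourgain, Golse and Wennberg \cite{BGW}.

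\begin{lemma}\label{lemG}
\textup{(i)} The measure $\tau(t)$ of $\{(x,\omega)\in Y\times\Sp:\ell(x,\omega)>t\}$ is at most $C/(1+t)$. For a pipe it is at most $C/(1+t)^2$.

\textup{(ii)} There are nonempty bounded open subsets $U_0,\dots,U_k$ of $\Gamma$, with $U_k=U_0+e_1$, such that every pair in $U_i\times U_{i+1}$ is joined by a chord. The lengths of these chords are bounded above and below, and their angles with $\Gamma$ are bounded below.
\end{lemma}

\begin{proof}
(i) Let $\zeta$ be a smooth function on $(\R/\Z)\times\T^2$ which has mean $1$ and vanishes on $Y$. If $\ell(x,\omega)>t$, then $t^{-1}\int_0^t\zeta(x-t'\omega)\dd t'=0$. Chebyshev's inequality and Parseval's identity give
\[
\tau(t)\le C\sum_{\mathbf k\ne0}|\hat\zeta_{\mathbf k}|^2\int_{\Sp}\min\big(1,|t\,\mathbf k\cdot\omega|^{-2}\big)\dd\omega\le\frac Ct .
\]
In a pipe, $\ell>t$ forces $|(\omega_2,\omega_3)|\le C/t$, which gives the second bound.

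(ii) Call two points of $\Gamma$ equivalent if a finite chain of chords joins them. By transversality, all pairs close to the two ends of a chord are also joined by chords. Every $y\in\Gamma$ is the end of a chord. Indeed, almost every ray from $y$ is dense modulo the periods, so it meets $\Gamma$ again. By Sard's theorem, almost every such ray does so transversally. Hence the equivalence classes are open.

For $x\in\CP$, consider the points of $\Gamma$ nearest to $x$. They lie on the boundary of a ball contained in $\CP$ and tangent to $\Gamma$ at these points. Any two of them are therefore joined by a chord, and they define one class. This class is locally constant in $x$, because limits of nearest points are nearest points. Since $\CP$ is connected, the class is constant. Comparing $x$ with $x+e_1$, we obtain a chain of chords from some $y$ to $y+e_1$. Take for $U_i$ small neighbourhoods of its vertices.
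\end{proof}

\begin{thebibliography}{99}

\bibitem{ADTY} K. Aoki, P. Degond, S. Takata and H. Yoshida, Diffusion models for Knudsen compressors, \emph{Phys. Fluids} 19 (2007), 117103.

\bibitem{AN} L. Arkeryd and A. Nouri, The stationary Boltzmann equation in $\R^n$ with given indata, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 1 (2002), 359--385.

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987), 803--847.

\bibitem{Ba} H. Babovsky, On Knudsen flows within thin tubes, \emph{J. Stat. Phys.} 44 (1986), 865--878.

\bibitem{BDG} C. Bardos, L. Dumas and F. Golse, Diffusion approximation for billiards with totally accommodating scatterers, \emph{J. Stat. Phys.} 86 (1997), 351--375.

\bibitem{BGT} C. B\"orgers, C. Greengard and E. Thomann, The diffusion limit of free molecular flow in thin plane channels, \emph{SIAM J. Appl. Math.} 52 (1992), 1057--1075.

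\bibitem{BGW} J. Bourgain, F. Golse and B. Wennberg, On the distribution of free path lengths for the periodic Lorentz gas, \emph{Comm. Math. Phys.} 190 (1998), 491--508.

\bibitem{Ca} R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, \emph{Comm. Pure Appl. Math.} 33 (1980), 651--666.

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CZ} Z. Chang and M. Zhong, Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions, arXiv:2611.08159.

\bibitem{CD} P. Charrier and B. Dubroca, Asymptotic transport models for heat and mass transfer in reactive porous media, \emph{Multiscale Model. Simul.} 2 (2003), 124--157.

\bibitem{CCLS} C.-C. Chen, I-K. Chen, T.-P. Liu and Y. Sone, Thermal transpiration for the linearized Boltzmann equation, \emph{Comm. Pure Appl. Math.} 60 (2007), 147--163.

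\bibitem{CDZ} H. Chen, R.-J. Duan and J. Zhang, Global dynamics of isothermal rarefied gas flows in an infinite layer, arXiv preprint, 2024.

\bibitem{DHWZ} R.-J. Duan, F. Huang, Y. Wang and Z. Zhang, Effects of soft interaction and non-isothermal boundary upon long-time dynamics of rarefied gas, \emph{Arch. Ration. Mech. Anal.} 234 (2019), 925--1006.

\bibitem{DLZ} R.-J. Duan, Z. Li and Z. Zhang, Shock profiles for the cutoff Boltzmann equation of a binary gas mixture, arXiv:2608.23056.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, \emph{Comm. Math. Phys.} 323 (2013), 177--239.

\bibitem{FK} S. Fukui and R. Kaneko, Analysis of ultra-thin gas film lubrication based on linearized Boltzmann equation, \emph{J. Tribology} 110 (1988), 253--261.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.

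\bibitem{Gu03} Y. Guo, Classical solutions to the Boltzmann equation for molecules with an angular cutoff, \emph{Arch. Ration. Mech. Anal.} 169 (2003), 305--353.

\bibitem{Gu10} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} 197 (2010), 713--809.

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{Kl} L. J. Klinkenberg, The permeability of porous media to liquids and gases, \emph{API Drilling and Production Practice} (1941), 200--213.

\bibitem{Kn} M. Knudsen, Die Gesetze der Molekularstr\"omung und der inneren Reibungsstr\"omung der Gase durch R\"ohren, \emph{Ann. Phys.} 333 (1909), 75--130.

\bibitem{Ma} N. Masmoudi, Homogenization of the compressible Navier--Stokes equations in a porous medium, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002), 885--906.

\bibitem{Me} R. Medina, The Boltzmann equation with non-isothermal Maxwell boundary conditions, arXiv:2604.13572.

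\bibitem{Re} O. Reynolds, On certain dimensional properties of matter in the gaseous state, \emph{Philos. Trans. R. Soc. London} 170 (1879), 727--845.

\bibitem{SS} F. Sharipov and V. Seleznev, Data on internal rarefied gas flows, \emph{J. Phys. Chem. Ref. Data} 27 (1998), 657--706.

\bibitem{So} Y. Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}, Birkh\"auser, 2007.

\end{thebibliography}

\end{document}
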